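\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}{t_{\mathrm{dis}}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title{The optimal dissipation rate of smooth steady flows\\ on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast a smooth, steady, incompressible flow on $\T^2$ can dissipate all mean-free data at small diffusivity $\nu$. The optimal dissipation time is of order $\nu^{-33/71}$. We first prove that no such flow has dissipation time $o(\nu^{-33/71})$, without any assumption on its stagnation points. We then show that this order is attained, with no logarithmic loss, by
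\[
u(x,y)=\bigl(1-\cos y,\ \sqrt2\,(1-\cos x)^5\bigr).
\]
This field is a pair of time-translating shear flows, of the kind studied by Benthaus, Coclite and Nobili, seen in the moving frame. Its translation speed is critical: at any larger or smaller speed the dissipation time is of order $\nu^{-1}$. The lower bound combines a non-stationary phase partition near the stagnation points with Minkowski's theorem. The upper bound follows from a resolvent estimate along thin stream tubes.
\end{abstract}

\section{Introduction}

Let $u$ be a smooth velocity field on $\T^2=\R^2/2\pi\Z^2$, and let $\Theta$ solve
\begin{equation}\label{adv}
\partial_t\Theta+u\cdot\nabla\Theta-\nu\Delta\Theta=0,\qquad \nabla\cdot u=0,\qquad \Theta(\cdot,0)=\Theta_0,
\end{equation}
with diffusivity $0<\nu\ll1$. We measure the decay of $\Theta$ by the dissipation time
\[
\td(u,\nu)=\inf\Bigl\{t\ge0:\ \|\Theta(t)\|_2\le\tfrac12\|\Theta_0\|_2\ \text{ for all }\Theta_0\in L^2\text{ with }\textstyle\int_{\T^2}\Theta_0=0\Bigr\}.
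\]
The Poincar\'e inequality gives $\td\lesssim\nu^{-1}$, and $u$ is called \emph{relaxation enhancing} if $\nu\,\td\to0$. This paper asks how small $\td$ can be when $u$ does not depend on time.

Constantin, Kiselev, Ryzhik \& Zlato\v{s} \cite{CKRZ} proved that a steady flow is relaxation enhancing exactly when $u\cdot\nabla$ has no non-constant eigenfunction in $H^1$. They also gave smooth examples on $\T^2$. The criterion provides no rate, and neither do its proof by Wei \cite{Wei} and its recent analogue for time averages \cite{SW}. If time dependence or a third dimension is allowed, the flow can be chaotic. There are time-periodic Lipschitz flows on $\T^2$ with the optimal dissipation time $|\log\nu|$ \cite{ELM}, and smooth steady flows on $\T^3$ that mix exponentially \cite{JZ}.

For steady planar flows, the quantitative theory concerns closed streamlines, and it discards the streamline average of the solution. The timescale is $\nu^{-1/2}$ for shear flows with simple critical points \cite{BCZ,CZD}. Bru\`e, Coti Zelati \& Marconi \cite{BCZM} showed that it is never shorter than $\nu^{-1/3}$ for a regular single-valued Hamiltonian; see \cite{DJS} for decay estimates in that setting. None of these flows is relaxation enhancing, since functions of the Hamiltonian decay only diffusively.

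A relaxation enhancing flow on $\T^2$ must have a mean velocity with irrational slope. Kochergin \cite{Koc} found mixing flows of this type, with degenerate stagnation points, and polynomial decay of correlations is known for some of them \cite{Fay,KR}. General results convert mixing rates into dissipation times \cite{CZDE,FI}, but with a loss: by \cite{CZDE}, even the mixing rate $t^{-1}$ would give only $\td\lesssim\nu^{-2/3}$. To our knowledge, the order of $\td$ was not known for any steady relaxation enhancing flow on $\T^2$, and the best possible order was open. We settle both points.

The translating-shear viewpoint comes from the work of Benthaus, Coclite \& Nobili \cite{BCN} on the shear $(\sin(y-ct),0)$. They show that translating the critical points of a shear, at a suitable speed, accelerates dissipation, and they study this effect in the frame where the flow is steady. We translate two orthogonal shears at once, which removes the need to discard any part of the datum. Our analysis of stagnation points resembles their non-stationary phase partition into two regions, where one integrates by parts in different variables, and a critical set that is estimated by its measure.

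\paragraph{A universal lower bound.}
Write $\av u$ for the mean of $u$. An irrational number has \emph{irrationality exponent two} if its continued fraction denominators satisfy $\log q_{j+1}/\log q_j\to1$. This holds for almost every number. It holds in particular for the \emph{badly approximable} numbers, for which $q_{j+1}/q_j$ is bounded.

\begin{thm}\label{thm:lower}
Every steady divergence-free field $u\in C^\infty(\T^2;\R^2)$ satisfies
\[
\limsup_{\nu\to0}\ \nu^{33/71}\,\td(u,\nu)>0 .
\]
If the slope of $\av u$ has irrationality exponent two, the lower limit is positive as well.
\end{thm}

In particular, no smooth steady flow dissipates all mean-free data on the timescale $\nu^{-1/3}$. The stagnation points of $u$ are allowed to be non-isolated or infinitely degenerate.

\paragraph{Critical translation speed.}
Let $\omega>0$ be badly approximable, for instance $\omega=\sqrt2$, and set
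\begin{equation}\label{ustar}
u_*(x,y)=\bigl(1-\cos y,\ \omega(1-\cos x)^5\bigr),\qquad \av{u_*}=\bigl(1,\tfrac{63}{8}\omega\bigr).
\end{equation}

\begin{thm}\label{thm:upper}
There are $c_0,\nu_0>0$ such that, for $0<\nu\le\nu_0$, every mean-free solution of \eqref{adv} with $u=u_*$ satisfies
\[
\|\Theta(t)\|_2\le \exp\Bigl(\frac\pi2-c_0\,\nu^{33/71}\,t\Bigr)\|\Theta_0\|_2,\qquad t\ge0 .
\]
Moreover $\td(u_*,\nu)\sim\nu^{-33/71}$.
\end{thm}

Hence $33/71=0.4647\ldots$ is the optimal exponent for smooth steady flows, and also for analytic ones. The following heuristic, which is not used in the proofs, explains its value. Suppose the stream function looks like $y^3-x^n$ near a stagnation point, with $n>6$. The streamline at level $h$ is then delayed by $|h|^{-\gamma}$, where $\gamma=\frac23-\frac1n$. After time $t$, a cloud of diffusing particles has width $\sqrt{\nu t}$ and length $t^\gamma$. It therefore cannot fill the torus before $t\sim\nu^{-1/(1+2\gamma)}$, which favours large $n$. On the other hand, particles that start very near the stagnation point stay there for a time $\nu^{-\gamma/(\gamma+2/3)}$, which favours small $n$. The larger of the two exponents equals $15/32$, $33/71$ and $7/15$ for $n=10$, $11$ and $12$, and it is smallest at $n=11$.

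\paragraph{Other translation speeds.}
The field $v=u_*-\av{u_*}$ is the sum of a horizontal and a vertical shear, both with mean zero. Let it translate:
\begin{equation}\label{uc}
u_c(z,t)=v\bigl(z+ct\av{u_*}\bigr),\qquad z=(x,y),\quad c\ge0 .
\end{equation}
In the moving frame $u_c$ becomes the steady field $v+c\av{u_*}$, which has the same dissipation time. Theorem~\ref{thm:upper} is the case $c=1$. Classical arguments show that no other speed enhances dissipation.

\begin{thm}\label{thm:speed}
For every fixed $c\ge0$ with $c\ne1$, one has $\td(u_c,\nu)\sim\nu^{-1}$.
\end{thm}

Sections~\ref{sec:lower}, \ref{sec:upper} and \ref{sec:speed} contain the proofs of Theorems~\ref{thm:lower}, \ref{thm:upper} and \ref{thm:speed}. The Appendix contains a criterion for slow decay and the local analysis of stagnation points.

\medskip
We write $A\lesssim B$ for $A\le CB$, where $C$ may depend on the flow and on fixed cut-offs but not on the small parameters. We write $A\sim B$ when both inequalities hold. The $L^p$ norm is $\|\cdot\|_p$, the mean over $\T^2$ is $\av\cdot$, and $\nabla^\perp=(\partial_y,-\partial_x)$. Functions may be complex valued, which does not change $\td$. Along a streamline, $dt$ denotes arc length divided by $|u|$. Throughout,
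\begin{equation}\label{scales}
\gamma=\tfrac{19}{33},\qquad \eps=\nu^{33/71},\qquad K=\eps^{-\gamma}=\nu^{-19/71},\qquad\text{so that}\quad \nu K^2=\eps .
\end{equation}

\section{A lower bound for all steady flows}\label{sec:lower}

Write $u=\nabla^\perp H$, where $H:\R^2\to\R$ is the sum of a linear and a periodic function. Our lower bounds come from approximate eigenfunctions. Suppose that $f\in H^1(\T^2)\setminus\{0\}$, $\lambda\in\R$, $S\in L^1$ and $G\in L^2$ satisfy
\begin{equation}\label{quasi}
|f|\le1,\qquad \|\av f\|_2\le\tfrac1{10}\|f\|_2,\qquad u\cdot\nabla f-i\lambda f=S+\dv G .
\end{equation}
Then Lemma~\ref{L:slow} gives
\begin{equation}\label{slow}
\td\gtrsim\frac{\|f\|_2^2}{\|S\|_1+\nu^{-1}\|G\|_2^2+\nu\|\nabla f\|_2^2}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:lower}}

\paragraph{Step 1: Closed orbits and critical sets.}
Suppose $u$ has a non-constant periodic orbit. In a neighbourhood of it, $H$ is single valued and has no critical points. A narrow bump function of $H$, extended by zero, is then a non-constant smooth first integral. After subtracting its mean and normalising, \eqref{slow} gives $\td\gtrsim\nu^{-1}$. So we may assume that there are no such orbits.

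Next we apply Lemma~\ref{L:dich}. Either $\td\gtrsim\nu^{-7/15}$, and we are done because $\frac7{15}>\frac{33}{71}$, or every point has a neighbourhood $U$ with the following property. For each small $\eps$ there is a smooth vector field $Z$ on $U$ such that, with $F=|Z|+|\dv Z|$,
\begin{equation}\label{Z}
\begin{gathered}
\int_U|1-Z\cdot\nabla H|\lesssim\eps^{1-\gamma},\qquad \int_UF\lesssim\eps^{-\gamma},\\
\sup_UF\lesssim\eps^{-1},\qquad \sup_h\int_{U\cap\{H=h\}}F\,dt\lesssim\eps^{-1-\gamma}.
\end{gathered}
\end{equation}
The field $Z$ is the direction of integration by parts, and the first bound measures the critical set. That bound also shows that $\{u=0\}$ has measure zero.

\paragraph{Step 2: The return time.}
By the Poincar\'e recurrence theorem, some orbit is recurrent without being fixed or periodic. Every such orbit of a smooth flow on a surface meets a smooth simple closed curve $\Sigma$ transverse to the flow \cite[Chapter 4]{PdM}. The flux through $\Sigma$ is non-zero, so $\Sigma$ does not separate $\T^2$. Since $\td(au,a\nu)=\td(u,\nu)/a$ for $a>0$, we may assume that the flux is $1$.

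Cut $\T^2$ along $\Sigma$. On the resulting cylinder, $H$ is well defined modulo $1$, and it maps each boundary circle diffeomorphically onto $\R/\Z$. For a regular value $h$, the set $\{H=h\}$ is a compact one-manifold with two boundary points and no closed component. It is therefore a single arc $\Gamma_h$. Gluing the cylinder back identifies the exit point at level $h$ with the entry point at level $h+\alpha$, for some constant $\alpha$. This constant is irrational, since there are no periodic orbits. The periods of $dH$ form the group
\[
\Z+\alpha\Z=2\pi\av{u_1}\Z+2\pi\av{u_2}\Z .
\]
Hence the slope of $\av u$ is irrational and $GL_2(\Z)$-equivalent to $\alpha$.

Put $[g](h)=\int_{\Gamma_h}g\,dt$. By Sard's theorem and the coarea formula, $\int_{\T^2}g=\int_0^1[g]\,dh$. For a smooth field $X$ and a smooth function $\chi$ on $\R/\Z$, apply the divergence theorem to $\chi(H)X$ on the cylinder. If $X$ is tangent to $\Sigma$, this gives $[X\cdot\nabla H]'=[\dv X]$ in distributions. For $X=\nabla H$, it shows that $[|u|^2]$ has bounded variation, so
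\begin{equation}\label{circ}
[|u|^2]\lesssim1 .
\end{equation}

Near $\Sigma$ we use the area-preserving coordinates $(h,\tau)$, where $h$ is the entry level and $\tau$ is the time since crossing $\Sigma$. The field $\partial_h$ is divergence free and tangent to $\Sigma$, and $\partial_h\cdot\nabla H=1$. A fixed partition of unity now produces a field $Z$ on $\T^2$ that equals $\partial_h$ near $\Sigma$. It satisfies the first three bounds of \eqref{Z} on $\T^2$, and $[F]\lesssim\eps^{-1-\gamma}$.

The truncated return time $r=[Z\cdot\nabla H]$ satisfies $r'=[\dv Z]$. Thus
\[
\|r'\|_1\lesssim\eps^{-\gamma},\qquad \|r-[1]\|_1\lesssim\eps^{1-\gamma},
\]
and its Fourier coefficients obey
\begin{equation}\label{fourier}
|\widehat r(m)|\lesssim\min\bigl\{|m|^{\gamma-1},\ \eps^{-\gamma}|m|^{-1}\bigr\},\qquad m\ne0 .
\end{equation}
The second bound is immediate, and it implies the first for $|m|\ge1/\eps$. For $|m|<1/\eps$, compare $r$ in $L^1$ with the function built in the same way from a parameter of order $1/|m|$.

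\paragraph{Step 3: An approximate time function.}
Assume that $\alpha$ has a continued fraction denominator $q$ with
\begin{equation}\label{q}
\nu^{-1/3}\le q\le\nu^{-24/71}.
\end{equation}
This holds along the sequence $\nu=q_j^{-3}$. It holds for all small $\nu$ if $\alpha$ has irrationality exponent two. It is therefore enough to prove that \eqref{q} implies $\td\gtrsim1/\eps$.

Let $d_m$ be the distance from $m\alpha$ to $\Z$. We split
\[
r(h)-\widehat r(0)=\bigl(w(h+\alpha)-w(h)\bigr)+\sigma'(h),
\]
where $w$ and $\sigma$ are real and mean free, $w$ carries the modes with $d_m\ge\nu m^2$, and $\sigma$ carries the others. Then
\[
\nu\|w'\|_2^2+\nu^{-1}\|\sigma\|_2^2\lesssim\sum_{m\ne0}|\widehat r(m)|^2D_m,\qquad D_m=\min\Bigl\{\frac{\nu m^2}{d_m^2},\frac1{\nu m^2}\Bigr\}.
\]
Any $q$ consecutive multiples of $\alpha$ are $1/(2q)$-separated modulo $1$. Hence $\sum_{0<|m|<q}d_m^{-2}\lesssim q^2$, and these modes contribute at most a constant times
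\[
\nu q^{2+2\gamma}\le\nu^{-5/71}=\eps^{1-2\gamma}.
\]
For $M\ge q$ we have $\nu M^2\ge1/q$. By separation, the sum of $D_m$ over $q$ consecutive integers of size $M$ is then $O(q)$. So $\sum_{M\le|m|<2M}D_m\lesssim M$. Summing over dyadic $M$, and using \eqref{fourier} and $\gamma>\frac12$, we obtain
\begin{equation}\label{cost}
\nu\|w'\|_2^2+\nu^{-1}\|\sigma\|_2^2\lesssim\eps^{1-2\gamma}=\eps K^2 .
\end{equation}

We now lift this splitting to $\T^2$. Fix a smooth $\psi(\tau)\ge0$ of integral one, supported in a short interval of positive times. On almost every $\Gamma_h$, define $\beta$ by
\[
u\cdot\nabla\beta=\dv Z-r'(h)\psi,\qquad \beta=0\ \text{ at the entry point}.
\]
Since $r'=[\dv Z]$, the function $\beta$ also vanishes at the exit point, and $|\beta|\le2[F]$. Integration by parts along each $\Gamma_h$ shows that
\[
Y=Z-\beta u-(r-\widehat r(0))\,\psi\,\partial_h
\]
is divergence free on $\T^2$ in distributions. By \eqref{circ},
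\[
\|\beta u\|_2^2\lesssim\int_0^1[F]^2\,dh\lesssim\eps^{-1-2\gamma}=\nu^{-1}.
\]
Also $\|Z\|_2^2\lesssim\eps^{-1-\gamma}$ and $\|r\|_\infty\lesssim\eps^{-\gamma}$, so $\nu\|Y\|_2^2\lesssim1\le\eps K^2$. Write $Y=-\nabla^\perp\phi_0$, where $\phi_0$ is a linear function plus a periodic $H^1$ function. Then
\[
u\cdot\nabla\phi_0=Y\cdot\nabla H=Z\cdot\nabla H-(r-\widehat r(0))\psi .
\]
Next, let $\phi_1$ equal $w(h)$ at the entry point of level $h$ and solve $u\cdot\nabla\phi_1=(w(h+\alpha)-w(h))\psi$. Beyond the support of $\psi$ we have $\phi_1=w(H+\alpha)$, so $\phi_1$ is smooth on $\T^2$. By \eqref{circ}, $\|\nabla\phi_1\|_2\lesssim\|w'\|_2$. With $\phi=\phi_0+\phi_1$ and $G_0=\sigma\psi\,\partial_h$, we conclude from \eqref{cost} that
\begin{equation}\label{phi}
u\cdot\nabla\phi=Z\cdot\nabla H-\dv G_0,\qquad \nu\|\nabla\phi\|_2^2+\nu^{-1}\|G_0\|_2^2\lesssim\eps K^2 .
\end{equation}

\paragraph{Step 4: A slowly decaying datum.}
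Averaging \eqref{phi} gives $\av u\cdot\av{\nabla\phi}=\av{Z\cdot\nabla H}\to1$. For small $\nu$, the parallelogram
\[
\bigl\{\kappa\av{\nabla H}+\lambda\av{\nabla\phi}:\ |\kappa|\le K,\ |\lambda|\le2/K\bigr\}
\]
therefore has area greater than $4$. By Minkowski's theorem it contains a non-zero point of $\Z^2$. Fix the corresponding $\kappa$ and $\lambda$. We have $\lambda\ne0$, because $\av{\nabla H}$ has irrational slope. The function
\[
f=\exp\bigl(i(\kappa H+\lambda\phi)\bigr)
\]
is periodic and has modulus one. It solves the equation in \eqref{quasi} with
\[
S=i\lambda\bigl((Z\cdot\nabla H-1)f+G_0\cdot\nabla f\bigr),\qquad G=-i\lambda fG_0 .
\]
From \eqref{scales}, \eqref{Z} and \eqref{phi},
\[
\nu\|\nabla f\|_2^2\lesssim\eps,\qquad \nu^{-1}\|G\|_2^2\lesssim\eps,\qquad \|S\|_1\lesssim|\lambda|\,\eps K\lesssim\eps .
\]
Integrating the equation gives $|\av f|\lesssim\|S\|_1/|\lambda|\lesssim\eps K\to0$. Hence \eqref{quasi} holds, and \eqref{slow} yields $\td\gtrsim1/\eps$. \qed

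\section{The critical translation speed}\label{sec:upper}

In this section $u=u_*$ and $\alpha=63\omega/8$, which is again badly approximable. Theorem~\ref{thm:upper} follows from a resolvent estimate.

\begin{prop}\label{P:res}
There are $c_0,\nu_0>0$ such that
\[
\|(u\cdot\nabla-\nu\Delta-i\lambda)f\|_2\ge c_0\,\eps\,\|f\|_2
\]
for all $0<\nu\le\nu_0$, all $\lambda\in\R$ and all mean-free $f\in H^2(\T^2)$.
\end{prop}

Indeed, by \cite[Theorem 1.3]{Wei}, an m-accretive operator $\mathcal L$ on a Hilbert space satisfies $\|e^{-t\mathcal L}\|\le e^{\pi/2-t\Psi}$, where $\Psi=\inf\{\|(\mathcal L-i\lambda)f\|:\lambda\in\R,\ \|f\|=1\}$. We apply this to $u\cdot\nabla-\nu\Delta$ on mean-free functions. The matching lower bound on $\td$ is the second part of Theorem~\ref{thm:lower}.

Before proving the proposition, we introduce coordinates and the basic estimates. On $\R^2$ put
\[
H=y-\sin y-\omega\int_0^x(1-\cos x')^5\,dx',\qquad \xi=x+y,\qquad J=u_1+u_2 .
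\]
The map $(H,\xi)$ is a homeomorphism of $\R^2$. It is a diffeomorphism away from the stagnation points $2\pi\Z^2$, and
\[
dH\,d\xi=J\,dx\,dy,\qquad u\cdot\nabla H=0,\qquad u\cdot\nabla\xi=J,\qquad |\nabla H|^2\lesssim J .
\]
We lift functions on $\T^2$ to $\R^2$ and also regard them as functions of $(H,\xi)$. Unless another measure is shown, integrals and norms use $dx\,dy$. In the new coordinates the period lattice is
\[
\Lambda=\{2\pi(k-\alpha j,\ j+k):j,k\in\Z\}.
\]
Since $\alpha$ is badly approximable, any $N$ consecutive multiples of $\alpha$ are $1/(CN)$-separated and $C/N$-dense modulo $1$. This has three consequences, for $0<\delta\le1$.
\begin{itemize}
\item[(L1)] Every $(h,s)\in\Lambda\setminus\{0\}$ satisfies $|h|(1+|s|)\gtrsim1$.
\item[(L2)] A rectangle $|H-h|\lesssim\delta$, $|\xi-s|\lesssim1/\delta$ covers each point of $\T^2$ a bounded number of times.
\item[(L3)] For a fixed large $C$, every rectangle $|H-h|\le\delta$, $|\xi-s|\le C/\delta$ covers $\T^2$.
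\end{itemize}

Suppose that Proposition~\ref{P:res} fails. Then there are sequences $\nu\to0$, $\eta\to0$, $\lambda\in\R$ and smooth mean-free $f$, whose index we suppress, such that
\begin{equation}\label{seq}
\|f\|_2=1,\qquad g=(u\cdot\nabla-\nu\Delta-i\lambda)f,\qquad \|g\|_2\le\eta^2\eps .
\end{equation}
We pass to subsequences freely, and $o(1)$ refers to this limit. The real and imaginary parts of $\int g\bar f$ give
\begin{equation}\label{apriori}
\|\nabla f\|_2\le\eta K,\qquad |\lambda|\le K .
\end{equation}
Moreover $(u\cdot\nabla-\nu\Delta)|f|^2=2\operatorname{Re}(\bar fg)-2\nu|\nabla f|^2$. Let $\varphi$ be a Lipschitz function supported in a rectangle as in (L2). Testing the equations for $f$ and $|f|^2$ with $\varphi$ gives
\begin{align}
\Bigl|\int_{\R^2}f\,(u\cdot\nabla\varphi+i\lambda\varphi)\Bigr|&\lesssim\eta\eps\|\varphi\|_\infty+\eta\nu K\|\nabla\varphi\|_2,\label{test1}\\
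\Bigl|\int_{\R^2}|f|^2\,u\cdot\nabla\varphi\Bigr|&\lesssim\eta\eps\|\varphi\|_\infty+\eta\nu K\|f\nabla\varphi\|_2 .\label{test2}
\end{align}

Let $Q_\delta(h,s)=\{|H-h|\le\delta,\ |\xi-s|\le1\}$. We call $s$ \emph{regular} if $s\in\pi+2\pi\Z$. On the strips $|\xi-s|\le1$ with $s$ regular, we have $J\gtrsim1$ and the coordinates are uniformly smooth. Fix $h$ and an integer $1\le n\lesssim1/\delta$. By (L2), among any $n$ consecutive regular values there is one, $s$, with $\int_{Q_{2\delta}(h,s)}|\nabla f|^2\lesssim\eta^2K^2/n$. For this $s$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{flat}
\int_{s-1}^{s+1}\ \sup_{|h'-h|\le2\delta}|f(h',\xi)-f(h,\xi)|^2\,d\xi\lesssim\frac{\eta^2K^2\delta}{n}.
\end{equation}

Finally, fix a smooth $\chi\ge0$ of integral one, supported in $[-1,1]$ and positive on $[-\frac12,\frac12]$. Put $\chi_\delta=\delta^{-1}\chi(\cdot/\delta)$ and
\[
A_\delta P(h,s)=\iint P\,\chi_\delta(H-h)\,\chi(\xi-s)\,dH\,d\xi .
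\]
For a function $P$ on $\T^2$, the function $A_\delta P$ is $\Lambda$-periodic with mean $\av{JP}/\av J$. If
\begin{equation}\label{tube}
\varphi=\chi_\delta(H-h)\,\zeta(\xi)
\end{equation}
and $\zeta$ is the compactly supported primitive of $\chi(\cdot-s)-\chi(\cdot-s')$, then
\begin{equation}\label{diff}
\int_{\R^2}P\,u\cdot\nabla\varphi=A_\delta P(h,s)-A_\delta P(h,s').
\end{equation}

The next proposition says that $|f|^2$ is spread over all stream tubes, down to width $\eps$.

\begin{prop}\label{P:equi}
Far enough along any sequence \eqref{seq}, and uniformly in $(h,s)\in\R^2$ and $\delta\ge\eps$,
\[
\iint_{Q_\delta(h,s)}|f|^2\,dH\,d\xi\sim\delta .
\]
\end{prop}

In particular, if $\delta\ge\eps$ and \eqref{flat} holds with right-hand side $o(1)$, then
\begin{equation}\label{trace}
\int_{s-1}^{s+1}|f(h,\xi)|^2\,d\xi\sim1 .
\end{equation}

\subsection{Proof of Proposition \ref{P:res}}

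We contradict \eqref{trace}. Step 1 treats $|\lambda|\le1/K$, and Steps 2--4 treat $1/K\le|\lambda|\le K$.

\paragraph{Step 1: Low frequencies.}
Let $|\lambda|\le1/K$. Any weak limit $f_\infty$ of $f$ is mean free and solves $u\cdot\nabla f_\infty=0$. A non-trivial character $e=\exp(i(aH+b\xi))$ of $\R^2/\Lambda$ is a smooth function on $\T^2$ with $u\cdot\nabla e=ibJe$. Here $b\ne0$, since $\alpha$ is irrational. Thus $f_\infty$ is orthogonal in $L^2(dH\,d\xi)$ to all these characters. So it is constant, and hence zero. In particular $\av{Jf}\to0$.

Put $\delta=\eta^{-1/2}/K$. The Poincar\'e inequality and \eqref{apriori} give $\eta K\ge1$, so $1/K\le\delta\le\eta^{1/2}$. With $n=\lceil1/\delta\rceil$, the right-hand side of \eqref{flat} is at most $\eta$. If $\varphi$ is as in \eqref{test1}, with $\|\varphi\|_\infty\lesssim\delta^{-1}$ and $\|\nabla\varphi\|_2\lesssim\delta^{-2}$, then
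\begin{equation}\label{low}
\Bigl|\int_{\R^2}f\,u\cdot\nabla\varphi\Bigr|\lesssim\frac{|\lambda|+\eps}{\delta}+\nu K^3\lesssim\eta^{1/2}+\nu^{14/71}=o(1).
\end{equation}
By \eqref{diff}, $A_\delta f(h,s)$ changes by $o(1)$ when $s$ changes by $O(1/\delta)$. At a value of $s$ satisfying \eqref{flat}, it changes by $o(1)$ when $h$ changes by at most $\delta$. By (L3), $A_\delta f$ is uniformly within $o(1)$ of its mean. Therefore $\sup|A_\delta f|=o(1)$.

Now fix $(h,s)$ satisfying \eqref{flat}, and let $f_0(\xi)=f(h,\xi)\mathbf 1_{|\xi-s|\le1}$. Use \eqref{tube} with
\[
\zeta'=\overline{f_0}-\Bigl(\int\overline{f_0}\,d\xi\Bigr)\chi(\cdot-s).
\]
This function is supported in a regular strip and is bounded in $L^2$ by \eqref{trace}, so \eqref{low} applies. Together with \eqref{flat} it gives
\[
\int|f_0|^2\,d\xi=\Bigl(\int\overline{f_0}\,d\xi\Bigr)A_\delta f(h,s)+o(1)=o(1),
\]
which contradicts \eqref{trace}.

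\paragraph{Step 2: Choice of a stream tube.}
From now on $1/K\le|\lambda|\le K$. In the coordinates $(x,(y-\sin y)^{1/3})$, Lemma~\ref{L:cusp} applies to $H$ at the origin, with $n=11$. We glue the field of that lemma to the coordinate field $\partial_H$ of $(H,\xi)$. This gives a periodic field $W$ with $W\cdot\nabla H=1$, smooth away from the stagnation points and equal to $\partial_H$ on the regular strips.

A \emph{passage} is a piece of streamline between two consecutive regular values of $\xi$. Suppose that its level differs by at least $R\le1$ from the level of every stagnation point in that range of $\xi$. In the notation of Lemma~\ref{L:cusp}, the passage then stays in $\{\rho\gtrsim R\}$ near these points. Summing over dyadic values of $\rho$ gives
\begin{equation}\label{passage}
\int_{\text{passage}}\bigl(|W|+|\dv W|\bigr)^p\,dt\lesssim R^{-p-\gamma},\qquad p=0,1,2 .
\end{equation}

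For small $h>0$, let $T(h)$ be the duration of the central passage $|\xi|\le\pi$ at level $h$. This passage crosses the interval $|x|\le h^{1/11}$ with horizontal speed $O(h^{2/3})$. Together with \eqref{passage}, this gives $T(h)\sim h^{-\gamma}$. Set
\[
h_1=(|\lambda|\eps)^{1/(1+\gamma)},\qquad L=\eps^2/\nu=\nu^{-5/71}.
\]
Since $K\eps=\nu^{14/71}$, we have $\eps\le h_1\le\nu^{8/71}=o(1/L)$. Between $h_1$ and a large fixed multiple of $h_1$, the function $T$ drops by an amount of order $h_1^{-\gamma}$. Cover this range by $O(h_1/\eps)$ consecutive steps of length $\eps$. One of them starts at a level $h_0\sim h_1$ with
\begin{equation}\label{shear}
|\lambda|\bigl(T(h_0)-T(h_0+\eps)\bigr)\gtrsim|\lambda|\,\eps\,h_1^{-1-\gamma}=1 .
\end{equation}

Take $h=h_0$, $\delta=\eps$ and $n=\lceil L\rceil$ in \eqref{flat}. Its right-hand side is then at most $\eta^2$. Choose regular values $s_-<0<s_+$ with $|s_\pm|\lesssim L$ at which it holds, and define
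\[
\mathcal T=\{h_0\le H\le h_0+\eps,\ \ s_--1\le\xi\le s_++1\}.
\]
In $\mathcal T$, the central passage satisfies \eqref{passage} with $R\sim h_1$. By (L1), the other $O(L)$ passages satisfy it with $R\sim1/L$.

\paragraph{Step 3: The phase along the tube.}
Let $\tau(H,\xi)=\int_{s_-}^{\xi}d\xi'/J$ be the travel time in $\mathcal T$, and put $\beta=W\cdot\nabla\tau$. The coordinates $(H,\tau)$ preserve area, and in them $W$ has components $(1,\beta)$. Hence
\[
u\cdot\nabla\beta=\dv W,\qquad \beta|_{\xi=s_-}=0,\qquad \nabla\tau=\beta\nabla H+(W_2,-W_1).
\]
The last identity is checked by taking scalar products with $u$ and $W$. By \eqref{passage}, the central passage contributes $O(1)$ to $\lambda\eps\beta$. All the others together contribute $O(K\eps L^{2+\gamma})=O(\nu^{1/71})$. In particular $|\lambda\beta|\lesssim1/\eps$ on $\mathcal T$. Furthermore,
\begin{equation}\label{gradtau}
\begin{gathered}
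\eps^{-2}\int_{\mathcal T}|\nabla H|^2\lesssim\frac L\eps=K^2,\\
\lambda^2\int_{\mathcal T}|W|^2\lesssim\lambda^2\eps\bigl(h_1^{-2-\gamma}+L^{3+\gamma}\bigr)\le\frac{h_1^\gamma}{\eps}+K^2\eps L^4\lesssim K^2 .
\end{gathered}
\end{equation}
Thus $\lambda^2\int_{\mathcal T}|\nabla\tau|^2\lesssim K^2$.

Consider the phase difference across the end of the tube,
\[
\Phi(a)=\lambda\bigl(\tau(h_0+\eps a,s_+)-\tau(h_0,s_+)\bigr),\qquad 0\le a\le1 .
\]
Its derivative $\Phi'=\lambda\eps\beta$ is bounded. Since the non-central passages contribute $o(1)$, \eqref{shear} gives $|\Phi(1)|\gtrsim1$. Along a subsequence, $\Phi$ converges uniformly to a non-constant continuous function $\Phi_\infty$. The functions $1$ and $e^{-i\Phi_\infty}$ are then linearly independent. We can therefore fix a complex-valued $\chi_*\in C_c^\infty(0,1)$ with
\begin{equation}\label{chistar}
\int_0^1\chi_*=1,\qquad \int_0^1\chi_*\,e^{-i\Phi_\infty}=0 .
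\end{equation}

\paragraph{Step 4: Conclusion.}
Let $f_\pm(\xi)=f(h_0,\xi)\,e^{-i\lambda\tau(h_0,\xi)}$ for $|\xi-s_\pm|\le1$, and $f_\pm=0$ otherwise. Let $\zeta$ be the compactly supported function with
\[
\zeta'=\overline{f_-}-b\,\mathbf 1_{|\xi-s_+|\le1},\qquad b=\frac12\int\overline{f_-}\,d\xi .
\]
By \eqref{trace}, $|b|+\|\zeta\|_\infty+\|\zeta'\|_2\lesssim1$. We test with
\[
\varphi=\frac1\eps\,\chi_*\Bigl(\frac{H-h_0}{\eps}\Bigr)\zeta(\xi)\,e^{-i\lambda\tau}.
\]
Step 3 gives $\|\varphi\|_\infty\lesssim1/\eps$ and $\|\nabla\varphi\|_2\lesssim K/\eps$. Since $u\cdot\nabla\tau=1$ and $\nu K^2=\eps$, estimate \eqref{test1} becomes
\[
\int_\R\int_0^1\bigl(fe^{-i\lambda\tau}\bigr)(h_0+\eps a,\xi)\,\chi_*(a)\,\zeta'(\xi)\,da\,d\xi=O(\eta).
\]
By \eqref{flat}, we may replace $f(h_0+\eps a,\xi)$ by $f(h_0,\xi)$ at a cost $O(\eta)$. On the regular strips $|\partial_H\partial_\xi\tau|\lesssim1$. Hence $\lambda\tau(h_0+\eps a,\xi)-\lambda\tau(h_0,\xi)$ equals $O(K\eps)$ on the strip around $s_-$, and $\Phi(a)+O(K\eps)$ on the strip around $s_+$. We arrive at
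\[
\int|f_-|^2\,d\xi=b\int f_+\,d\xi\int_0^1\chi_*\,e^{-i\Phi}\,da+o(1).
\]
The right-hand side is $o(1)$ by \eqref{chistar}, which contradicts \eqref{trace}. \qed

\subsection{Proof of Proposition \ref{P:equi}}

\paragraph{Step 1: Equidistribution of the flux.}
Put
\[
E_\delta=A_\delta|f|^2,\qquad \mu=\frac{\av{J|f|^2}}{\av J}\lesssim1,\qquad M=1+\sup_{\eps\le\delta\le\nu^{1/3}}\ \sup_{\R^2}E_\delta .
\]
The number $M$ is finite for each member of the sequence. By covering,
\begin{equation}\label{box}
\int_{Q_\delta(h,s)}J|f|^2\lesssim M\delta\qquad\text{for all }\delta\ge\eps .
\end{equation}

Fix $\eps\le\delta\le\nu^{1/3}$ and let $n=\lceil\delta^2/\nu\rceil\lesssim1/\delta$. For $|s-s'|\lesssim n$, the test function in \eqref{diff} satisfies
\[
\|f\nabla\varphi\|_2\lesssim\delta^{-2}\sqrt{nM\delta}+\delta^{-1}\lesssim\sqrt{M/(\nu\delta)} .
\]
Hence \eqref{test2} gives
\begin{equation}\label{along}
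|E_\delta(h,s)-E_\delta(h,s')|\lesssim\eta\sqrt{M\eps/\delta}.
\end{equation}
Now let $\delta\le\delta'\le\nu^{1/3}$ and $|h'-h|+\delta'\le2\delta$. Choose a regular $s_0$ within $O(n)$ of $s$ at which \eqref{flat} holds. Its right-hand side is at most $\eta^2\eps/\delta$. By the triangle inequality in $L^2$, both $E_\delta(h,s_0)^{1/2}$ and $E_{\delta'}(h',s_0)^{1/2}$ lie within $O(\eta\sqrt{\eps/\delta})$ of
\[
\Bigl(\int|f(h,\xi)|^2\chi(\xi-s_0)\,d\xi\Bigr)^{1/2}.
\]
Combining this with \eqref{along} at the widths $\delta$ and $\delta'$, we find
\begin{equation}\label{across}
|E_\delta(h,s)-E_{\delta'}(h',s')|\lesssim\eta\sqrt{M\eps/\delta}\qquad\text{for }|s-s'|\lesssim n .
\end{equation}

For $\delta=\delta'=\nu^{1/3}$ we have $n\sim1/\delta$. Then (L3) and \eqref{across} show that $E_\delta$ is uniformly within $O(\eta\sqrt M)$ of its mean $\mu$. For smaller $\delta$, apply \eqref{across} repeatedly with $h'=h$ and $\delta'=\min\{2\delta,\nu^{1/3}\}$. The errors form a geometric series, so
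\[
\sup|E_\delta-\mu|\lesssim\eta\sqrt M\qquad\text{for }\eps\le\delta\le\nu^{1/3}.
\]
It follows that $M\lesssim1+\eta\sqrt M$, and hence $M\lesssim1$. Thus \eqref{box} is the required upper bound. Also $E_\eps=\mu+o(1)$ uniformly, so the lower bound follows once we show that $\mu\gtrsim1$.

\paragraph{Step 2: No concentration at the stagnation point.}
Let $B_R=\{|x|\le R^{1/11},\ |y|\le R^{1/3}\}$ and $R_0=K^{-3}$. For small $R\ge R_0$, put $\delta=\max\{R,\eps\}$, so that $|H|\le C_1\delta$ on $B_R$. Fix a smooth compactly supported $\chi_0\ge0$ equal to $1$ on $[-1,1]$, and set
\[
\varphi=\chi_0\Bigl(\frac{H}{C_1\delta}\Bigr)\chi_0(\xi)\,\psi_R,\qquad \psi_R=\arctan\frac{x}{R^{1/11}}+\arctan\frac{y}{R^{1/3}} .
\]
Both components of $u$ are non-negative, so $u\cdot\nabla\psi_R\ge0$ everywhere. On $B_R\setminus B_{R/2}$ we have $u\cdot\nabla\psi_R\gtrsim R^\gamma$, because $\frac23-\frac1{11}=\frac{10}{11}-\frac13=\gamma$. By \eqref{box}, the term in which $u\cdot\nabla$ falls on $\chi_0(\xi)$ contributes $O(\delta)$ to the left-hand side of \eqref{test2}. Again by \eqref{box},
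\[
\|f\nabla\varphi\|_2\lesssim\delta^{-1/2}+R^{-1/3}\lesssim K .
\]
Therefore \eqref{test2} yields
\[
\int_{B_R\setminus B_{R/2}}|f|^2\lesssim R^{-\gamma}\max\{R,\eps\}.
\]
On the innermost rectangle, the Poincar\'e inequality in $y$ gives
\[
\int_{B_{R_0}}|f|^2\lesssim\int_{B_{2R_0}\setminus B_{R_0}}|f|^2+R_0^{2/3}\|\partial_yf\|_2^2,
\]
and the last term is at most $\eta^2$. Summing over dyadic scales, we obtain
\[
\int_{B_R}|f|^2\lesssim R^{1-\gamma}+\eps R_0^{-\gamma}+\eta^2 .
\]
Here $\eps R_0^{-\gamma}=\eps^{1-3\gamma^2}=\eps^{2/363}\to0$. So for a fixed small $R$, at least half of the mass of $|f|^2$ eventually lies in $\T^2\setminus B_R$. On that set $J\gtrsim1$, and hence $\mu\gtrsim1$. \qed

\section{Other translation speeds}\label{sec:speed}

In the moving frame, the field \eqref{uc} becomes
\[
U=\bigl(c-\cos y,\ \omega(1-\cos x)^5-(1-c)\alpha\bigr),\qquad \alpha=\tfrac{63}8\omega .
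\]

\subsection{Proof of Theorem \ref{thm:speed}}

Only the lower bound needs proof. If $0\le c<1$, each component of $U$ has two simple zeros, with derivatives of opposite signs. The stream function then has a non-degenerate local minimum, which is surrounded by periodic orbits. Step 1 of Section~\ref{sec:lower} gives $\td\gtrsim\nu^{-1}$.

If $c>1$, we use Kolmogorov's linearisation \cite{Kol}. Let $H$ be the stream function of $U$, and let $\xi=x+y$ and $J=U_1+U_2>0$. Then $(H,\xi)$ is a diffeomorphism from $\T^2$ onto a flat torus, on which $U\cdot\nabla=J\partial_\xi$. The characters of this torus are $e=\exp(i(aH+b\xi))$, indexed by $(j,k)\in\Z^2$, with $b=(j+\alpha k)/(1+\alpha)$. Let $m_0>0$ be the mean of $1/J$ on it. Since $\alpha$ is badly approximable, the equation $\partial_\xi\phi=1/J-m_0$ has a smooth real periodic solution, given by its Fourier series. For a non-trivial character $e$, the function $f=e\exp(ib\phi/m_0)$ satisfies $U\cdot\nabla f=i(b/m_0)f$. It is mean free because $b\ne0$, and \eqref{slow} gives $\td\gtrsim\nu^{-1}$. \qed

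\appendix
\section{Appendix}

\subsection{Slowly decaying data}

The following lemma adds error terms to the eigenfunction argument of \cite{CKRZ}. The weights $\nu$ and $\nu^{-1}$ are those of the variational principles for effective diffusivity \cite{FP}.

\begin{lemma}\label{L:slow}
Let $u$ be smooth, steady and divergence free. Then \eqref{quasi} implies \eqref{slow}, with an absolute constant.
\end{lemma}

\begin{proof}
Let $\Theta$ solve \eqref{adv} with datum $f$. The maximum principle gives $|\Theta|\le1$, and the energy identity gives $\int_0^t\|\nabla\Theta\|_2\le\sqrt{t/2\nu}\,\|f\|_2$. Integration by parts shows that
\[
\Bigl|\frac{d}{dt}\Bigl(e^{i\lambda t}\int\Theta\bar f\Bigr)\Bigr|\le\|S\|_1+\bigl(\|G\|_2+\nu\|\nabla f\|_2\bigr)\|\nabla\Theta\|_2 .
\]
At time $t=\td$ we have $\|\Theta(t)\|_2\le(\frac12+\frac1{10})\|f\|_2$. Denote the right-hand side of \eqref{slow} by $t_0$. Integrating up to $\td$ and dividing by $\|f\|_2^2$, we get $\frac25\le\td/t_0+\sqrt{\td/t_0}$.
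\end{proof}

\subsection{Stagnation points}

Let $u=\nabla^\perp H$ with $H$ smooth. A smooth change of coordinates multiplies the area and $dt$ by a smooth positive factor. It changes the divergence of a field $Z$ by $O(|Z|)$. All the estimates below may therefore be checked in any smooth chart.

\begin{lemma}\label{L:cusp}
Let $H=y^3+A(x)y+B(x)$, where $A=O(x^8)$ and $B$ vanishes at $0$ to order exactly $n$, with $2\le n\le11$. Put $\rho=|x|^n+|y|^3$. On a punctured neighbourhood of the origin there are a smooth function $D\sim\rho^2$ and a smooth field $W$ with
\[
W\cdot\nabla H=1,\qquad |W|+|\dv W|\lesssim\rho^{-1},\qquad |W\cdot\nabla D|\lesssim\rho .
\]
For small $R$, each level set of $H$ spends a total time $O(R^{-\gamma})$ in $\{R\le\rho\le2R\}$.
\end{lemma}

\begin{proof}
Put $V=(x^2B',y^4)$ and
\[
D=V\cdot\nabla H=(xB')^2+3y^6+x^2B'A'y+Ay^4 .
\]
Since $\frac8n+\frac13>1$, the last two terms are $o(\rho^2)$, so $D\sim\rho^2$. We also have $|V|+|\dv V|\lesssim\rho$ and $|x\partial_xD|+|y\partial_yD|\lesssim\rho^2$. Hence $|V\cdot\nabla D|\lesssim\rho^3$, and $W=V/D$ has the stated properties.

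Cover $\{R\le\rho\le2R\}$ by two regions. Where $|y|^3\ge R/2$, we have $\partial_yH\sim R^{2/3}$, and a level set meets each vertical line at most twice. There $dt=|dx|/|\partial_yH|$. Where $|x|^n\ge R/2$, we have $|\partial_xH|\sim R^{1-1/n}$, and a level set meets each horizontal line at most twice. There $dt=|dy|/|\partial_xH|$. In both regions the total time is $O(R^{1/n-2/3})$, and $\frac1n-\frac23\ge-\gamma$.
\end{proof}

\begin{lemma}\label{L:dich}
Let $u$ be smooth, steady and divergence free. Either $\td\gtrsim\nu^{-7/15}$ for all small $\nu$, or every point has a neighbourhood $U$ on which fields satisfying \eqref{Z} exist for all small $\eps$.
\end{lemma}

\begin{proof}
Near a point where $u\ne0$, take $Z=\nabla H/|\nabla H|^2$. Now let the origin be a stagnation point, with $H(0)=0$. Fix a smooth function $0\le\vartheta\le1$ that vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$, and put $\chi_0=1-\vartheta$.

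Suppose first that $H$ vanishes to order at least four. We use \eqref{slow} with $f=\chi_0(x/a)\chi_0(y/a)$, $\lambda=0$ and $G=0$. Since $|u\cdot\nabla f|\lesssim a^2$, we get $1/\td\lesssim a^2+\nu a^{-2}$. The choice $a=\nu^{1/4}$ gives $\td\gtrsim\nu^{-1/2}$, so the first alternative holds.

Otherwise, after a rotation, $H(0,y)$ vanishes to order two or three. By \cite[Theorem 7.5.13]{Hor}, a smooth change of coordinates $(x,y)\mapsto(x,\tilde y(x,y))$ brings $\pm H$ to the form
\[
y^2+B(x)\qquad\text{or}\qquad y^3+A(x)y+B(x),
\]
respectively, with smooth $A$ and $B$ vanishing at $0$. Since the origin is a critical point, $B'(0)=0$. There are four cases.

\smallskip\noindent\emph{Case 1: $H=y^2+B(x)$.}
Take $Z=\vartheta(y/\sqrt\eps)(2y)^{-1}\partial_y$. Then $F\lesssim y^{-2}\mathbf 1_{|y|\ge\sqrt\eps}$, and a level set spends time $O(\eps^{-1/2})$ in the support of $Z$. So \eqref{Z} holds even with $\frac12$ in place of $\gamma$.

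\smallskip\noindent\emph{Case 2: $H$ is cubic in $y$, and $A$ vanishes to order at most $7$.}
Put
\[
\ell(x)=(A^2+\eps^{4/3})^{1/4},\qquad \delta(x)=\sqrt{\eps\ell},\qquad Z=\frac{\vartheta(\partial_yH/\delta)}{\partial_yH}\,\partial_y .
\]
We have $\delta\gtrsim\max\{\eps^{2/3},\eps^{1/2}|x|^{7/4}\}$, and therefore
\begin{equation}\label{intdelta}
\int\frac{dx}{\delta(x)}\lesssim\eps^{-4/7}\le\eps^{-\gamma}.
\end{equation}
Fix $x$. The critical set $\{y:|3y^2+A|\le2\delta\}$ has length at most a constant times
\[
\delta(|A|+\delta)^{-1/2}\le\delta/\ell=\eps/\delta .
\]
On the support of $Z$ we have $|\partial_yH|\ge\delta$, $|Z|\le1/\delta$ and $|\dv Z|\lesssim|y|/(\partial_yH)^2$. Using $\partial_yH$ as the integration variable in the second term of $F$, we get $\int F\,dy\lesssim1/\delta$. Since $|y|\lesssim|\partial_yH|^{1/2}+\ell$, we also have
\[
F\lesssim\delta^{-3/2}+\ell\delta^{-2}\lesssim\eps^{-1}.
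\]
Finally, a level set meets each vertical line at most three times. So it spends time at most $3\int dx/\delta$ in the support of $Z$. All four bounds in \eqref{Z} now follow from \eqref{intdelta}.

\smallskip\noindent\emph{Case 3: $H$ is cubic in $y$, $A=O(x^8)$, and $B$ vanishes to order $n\le11$.}
Take $Z=\vartheta(D/\eps^2)W$, with $D$ and $W$ from Lemma~\ref{L:cusp}. Then $Z$ is supported in $\{\rho\gtrsim\eps\}$, where $F\lesssim1/\rho$, and $Z\cdot\nabla H=1$ outside $\{\rho\lesssim\eps\}$. The set $\{\rho\le R\}$ has area $O(R^{1/n+1/3})=O(R^{1-\gamma})$. We obtain \eqref{Z} by summing over dyadic values of $\rho$, using the time bound of Lemma~\ref{L:cusp} for the last estimate.

\smallskip\noindent\emph{Case 4: $H$ is cubic in $y$, $A=O(x^8)$, and $B=O(x^{12})$.}
Take $f=\chi_0(x/a)\chi_0(y/a^4)$. On its support $|\partial_yH|\lesssim a^8$ and $|\partial_xH|\lesssim a^{11}$, so $|u\cdot\nabla f|\lesssim a^7$. By \eqref{slow}, $1/\td\lesssim a^7+\nu a^{-8}$. The choice $a=\nu^{1/15}$ gives the first alternative.
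\end{proof}

\end{document}
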